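# Doubly exponential lower bounds for Hales–Jewett numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-colour Hales–Jewett number satisfies $\mathrm{HJ}(k,2)\ge 2^{2^{c\sqrt{k/\log k}}}$ for large $k$. Previous lower bounds were singly exponential. For fixed $k$ we prove $\mathrm{HJ}(k,r)\ge\exp(c_k(\log r)^{k-1})$, and we construct line-free subsets of $[k]^n$ of density $\exp(-O_k((\log n)^{1/(k-1)}))$. In both of these bounds, $k-1$ replaces the exponent $\lceil\log_2k\rceil$ that comes from Rankin's construction.

## 1. Introduction

Let $w\in([k]\cup\{*\})^n$ be a word with at least one star, and let $w(i)$ be the word obtained by replacing every star by $i$. The set $\{w(1),\dots,w(k)\}$ is a *line* in $[k]^n$. The Hales–Jewett number $\mathrm{HJ}(k,r)$ is the least $n$ such that every $r$-colouring of $[k]^n$ has a monochromatic line [8]. The density Hales–Jewett number $c_{n,k}$ is the largest size of a subset of $[k]^n$ containing no line. Logarithms are natural unless a base is shown.

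### Previous bounds

Shelah [15] proved a primitive recursive upper bound on $\mathrm{HJ}(k,r)$. The standard lower bounds come from van der Waerden numbers, through
$$\mathrm{HJ}(k,r)\ge \frac{W(k,r)-1}{k-1}.\tag{1}$$

**Large alphabets.** For two colours, Berlekamp's bound [3] was recently extended to $W(k,2)\ge(1-o(1))k2^{k-1}$ for all $k$ [14]. This gives $\mathrm{HJ}(k,2)\ge(1-o(1))2^{k-1}$. Beck, Pegden and Vijay [1] proved exponential bounds for the tic-tac-toe version of the problem.

Fox and Hunter [5] proved that, for large $k$, one has $W(k,3)>2^{k(\log^*k)/4}$, and $W(k,r)\ge r^{(1-\varepsilon)k\log k}$ when $r\ge(\log k)^{3/\varepsilon}$. Colourings that beat (1) are known for small parameters; see Mouhib [11] and the references there.

To my knowledge, no lower bound beyond $\exp(k^{1+o(1)})$ was known for any fixed number of colours. If Graham's conjecture $W(k,2)\le 2^{k^2}$ [6] is true, then (1) can never give more than $2^{k^2}$ for two colours.

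**Fixed alphabets.** Using the progression-free sets of Behrend [2] and Rankin [13], Polymath [12] proved
$$c_{n,k}\ge k^n\exp\big(-O_k((\log n)^{1/\lceil\log_2k\rceil})\big).$$
The same sets give $\mathrm{HJ}(k,r)\ge\exp(\Omega_k((\log r)^{\lceil\log_2k\rceil}))$. Later constructions, such as [4, 9], improve the implied constants but not the exponent. Shraibman [16, Section 4, Problem 2] asked for an improvement and predicted that one exists for every $k>3$.

### New results

**Theorem 1.** Let $k\ge3$ and $2\le r\le2^k$. Then
$$\mathrm{HJ}(k,r)\ge2^{2^L},\qquad\text{where}\quad L=\Big\lfloor10^{-6}\sqrt{k\log_2r/\log k}\Big\rfloor .$$
Moreover, $\mathrm{HJ}(k,2^k)\ge2^{2^{\lfloor k/640\rfloor}}$.

In particular,
$$\mathrm{HJ}(k,2)\ge2^{2^{k^{1/2-o(1)}}}.$$
This settles whether the two-colour Hales–Jewett numbers grow only exponentially: they eventually exceed $\exp(k^C)$ for every $C$. We make no attempt to optimise constants.

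In dimensions of this size one can even put every colour on every line.

**Theorem 2.** Let $k\ge3$, $2\le q\le k$ and $L=\lfloor10^{-6}\sqrt{k/(q\log k)}\rfloor$. If $n<2^{2^L}$, then $[k]^n$ has a $q$-colouring in which every line contains all $q$ colours. Consequently $c_{n,k}\ge(1-1/q)k^n$.

The last theorem improves the Rankin exponent for every $k\ge4$, and so solves Shraibman's problem in the range he predicted.

**Theorem 3.** For each $k\ge3$ there is a constant $C_k>0$ such that, for all $n,r\ge2$,
$$c_{n,k}\ge k^n\exp\big(-C_k(\log n)^{1/(k-1)}\big)
\qquad\text{and}\qquad
\mathrm{HJ}(k,r)\ge\exp\big((C_k^{-1}\log r)^{k-1}\big).$$

### Method and credit

We start from the work of Hambardzumyan, Pitassi, Sherif, Shirley and Shraibman [9] on the communication problem ExactlyN. Behrend's method replaces integers by digit vectors and then uses convexity, and it must pay for the carries. The key idea of [9] is to deal with the carries while the summands are still separate variables, before projecting to an arithmetic progression. One can then record a shift that makes the input "nice", at a cost of less than one bit per digit.

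In Section 3 we make this saving exponential. With $a$ variables, a single shift described by $2a$ bits serves $2^{\Omega(a)}$ digit positions. To achieve this we replace Behrend's sum of squares by a sum of cosine products, which is subharmonic at nice inputs. Using one short message for exponentially many positions is analogous to the missing-column trick of Grolmusz [7].

The resulting colouring has exponentially many colours. In Section 4 we reduce them to two, at a polynomial cost in the size of the alphabet.

Section 6 uses the carry reduction of [9] differently. That paper applies it once and then passes to Rankin's recursion, in which each round doubles the number of points required. We never pass to progressions, and each round costs only one point.

The only external result used in the proofs is Hoeffding's inequality [10]. It states that if $X$ is a sum of $a$ independent random variables, each confined to an interval of length $\ell$, then for $t\ge 0$,
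$$\Pr(X\le\mathbb EX-t)\le\exp\big(-2t^2/(a\ell^2)\big).$$

## 2. Lines and corners

A *$k$-corner of side $y$* is a tuple
$$(x+ye_1,\dots,x+ye_k),\qquad x\in\mathbb Z^k,\quad y\in\mathbb Z\setminus\{0\},$$
where $e_1,\dots,e_k$ is the standard basis.

We use the standard letter-count map, as in [12]. For $u\in[k]^n$, let $\tau(u)\in\mathbb Z^k$ record how often each letter occurs in $u$. If $w$ has $y$ stars and $x$ counts its other letters, then $\tau(w(i))=x+ye_i$. Thus
$$\tau\text{ maps each line in }[k]^n\text{ onto a }k\text{-corner of side }y\in[n].\tag{2}$$
All our colourings of $[k]^n$ are pulled back through $\tau$.

If $[k]^n$ has an $r$-colouring with no monochromatic line, then so does every cube of smaller dimension, by fixing coordinates. In that case $\mathrm{HJ}(k,r)\ge n+1$.

## 3. One shift for exponentially many digits

Call a function on $[b]$ *spread* if it takes no value more than $(1-\frac1{128})b$ times. A spread function is not constant.

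**Proposition 4.** Let $L\ge1$ be an integer and let $b=640L$. There is a colouring $\psi:\mathbb Z^b\to[2^b]$ such that the function
$$i\mapsto\psi(z+ye_i)\qquad(i\in[b])$$
is spread for every $z\in\mathbb Z^b$ and every integer $y$ with $0<y<2^{2^L}$.

**Proof.** Put $a=160L$ and $d=2^L$, so that $b=4a$.

*Step 1: two functions on the circle.* Define
$$h(\theta)=2+\cos2\pi\theta,\qquad g(\theta)=\frac{-\cos2\pi\theta}{2+\cos2\pi\theta}.$$
Then $1\le h\le3$ and $-\frac13\le g\le1$. The addition formula for the cosine gives, for all real $\theta$ and $\eta$,
$$h(\theta+\eta)+h(\theta-\eta)-2h(\theta)=4\sin^2(\pi\eta)\,g(\theta)h(\theta).\tag{3}$$

Let $\Omega=\{0,\frac14,\frac12,\frac34\}$. Write $u=\cos2\pi\theta$ and $v=\sin2\pi\theta$. As $\omega$ runs over $\Omega$, the value $\cos2\pi(\theta+\omega)$ runs over $\pm u,\pm v$. Hence, for every $\theta$,
$$\frac14\sum_{\omega\in\Omega}g(\theta+\omega)=\frac14\left(\frac{2u^2}{4-u^2}+\frac{2v^2}{4-v^2}\right)\ge\frac{u^2+v^2}{8}=\frac18.\tag{4}$$

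*Step 2: choosing a shift.* Say that $s\in\Omega^a$ is *nice* for $x\in\mathbb Z^a$ if
$$\sum_{i=1}^a g(2^{-j}x_i+s_i)\ge\frac a{16}\qquad\text{for every }j\in[d].\tag{5}$$

Fix $x$ and choose $s$ uniformly at random. For each $j$, the sum in (5) has independent terms, each lying in an interval of length $4/3$. Its mean is at least $a/8$ by (4). By Hoeffding's inequality, it is smaller than $a/16$ with probability at most
$$\exp\left(-\frac{2(a/16)^2}{a(4/3)^2}\right)=e^{-9a/2048}=e^{-45L/64}<2^{-L}.$$
There are $2^L$ values of $j$, so every $x$ has a nice shift. Fix one and call it $s(x)$.

*Step 3: a colouring of $\mathbb Z^a$.* For $s\in\Omega^a$ and $j\in[d]$, define
$$P_{s,j}(x)=\prod_{i=1}^a h(2^{-j}x_i+s_i),\qquad\Phi_s(x)=\sum_{j=1}^dP_{s,j}(x).$$
Colour $x\in\mathbb Z^a$ by
$$\varphi(x)=\big(s(x),\ \lfloor16\,\Phi_{s(x)}(x)\rfloor\big).$$
Since $1\le P_{s,j}\le3^a$, the number of colours is at most
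$$4^a\cdot16d\cdot3^a=12^a\,2^{L+4}\le16^a=2^b.$$

*Step 4: many directions change the colour.* Fix $x\in\mathbb Z^a$ and an integer $y$ with $0<y<2^d$. Let
$$I=\{i\in[a]:\varphi(x+ye_i)=\varphi(x-ye_i)=\varphi(x)\}.$$
We claim that $|I|<31a/32$. Suppose otherwise. Put $s=s(x)$ and
$$D=\sum_{i\in I}\big(\Phi_s(x+ye_i)+\Phi_s(x-ye_i)-2\Phi_s(x)\big).$$

For $i\in I$, the points $x\pm ye_i$ have the same colour as $x$. They therefore have the same shift $s$, and $|\Phi_s(x\pm ye_i)-\Phi_s(x)|<1/16$. It follows that $D<a/8$.

On the other hand, moving in direction $e_i$ changes only the $i$th factor of each product $P_{s,j}$. So (3) gives
$$D=\sum_{j=1}^d4\sin^2(\pi y/2^j)\,P_{s,j}(x)\sum_{i\in I}g(2^{-j}x_i+s_i).\tag{6}$$
By (5) and $g\le1$, each inner sum is at least $a/16-a/32=a/32$. Hence every term of the outer sum is nonnegative.

Since $0<y<2^d$, there is a $j\in[d]$ such that $y$ is an odd multiple of $2^{j-1}$. For this $j$ we have $\sin^2(\pi y/2^j)=1$, and the corresponding term of (6) is at least $4\cdot1\cdot a/32$. Thus $D\ge a/8$. This contradiction proves the claim.

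*Step 5: passing to corners.* Let $p_1,\dots,p_b$ be the list consisting of the $2a$ vectors $\pm e_i\in\mathbb Z^a$ and $2a$ copies of $0$. Let $T:\mathbb Z^b\to\mathbb Z^a$ be the linear map with $Te_i=p_i$, and put $\psi=\varphi\circ T$.

With $x=Tz$, we have $\psi(z+ye_i)=\varphi(x+yp_i)$. By Step 4, more than $a/32=b/128$ indices $i$ give a colour different from $\varphi(x)$. Every other colour is missed by the $b/2$ indices with $p_i=0$. So the function is spread. ∎

## 4. Trading colours for letters

We now apply $\psi$ to $m$ different projections of a corner in $\mathbb Z^k$. With suitable projections, every corner receives at least $k/2$ distinct colour vectors. The number of possible sets of colour vectors will be at most $2^{mb^2}$, however many corners there are. A union bound can then be taken over these sets.

**Lemma 5.** Let $b\ge2$, $k>512\,b\log b$ and $m=\lceil256\log(4k)\rceil$. There are maps $\pi_1,\dots,\pi_m:[k]\to[b]$ with the following property. For every tuple $f=(f_1,\dots,f_m)$ of spread functions on $[b]$, the set
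$$S_f=\big\{\big(f_1(\pi_1(i)),\dots,f_m(\pi_m(i))\big):i\in[k]\big\}$$
has at least $k/2$ elements.

**Proof.** Choose all the values $\pi_t(i)$ independently and uniformly from $[b]$. The size of $S_f$ depends on each $f_t$ only through its partition of $[b]$ into level sets. It therefore suffices to consider at most $b^{bm}$ tuples $f$.

Fix one such tuple, and let $v_i$ be the vector in $S_f$ indexed by $i$. The vectors $v_1,\dots,v_k$ are independent. Each takes any given value with probability at most
$$(1-1/128)^m\le p:=e^{-m/128}.$$
By the choice of $m$, we have $4kp\le e^{-m/256}<1$.

Call $i$ a *repeat* if $v_i\in\{v_1,\dots,v_{i-1}\}$. Conditional on $v_1,\dots,v_{i-1}$, this has probability at most $kp$. So a given set $J\subseteq[k]$ consists of repeats with probability at most $(kp)^{|J|}$.

If $|S_f|<k/2$, then there are more than $k/2$ repeats. Hence
$$\Pr(|S_f|<k/2)\le2^k(kp)^{k/2}=(4kp)^{k/2}\le e^{-mk/512}.$$
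Finally, $b^{bm}e^{-mk/512}<1$ by the hypothesis on $k$. ∎

**Proposition 6.** Let $L\ge1$ and $r,q\ge2$ be integers. Let $b=640L$, $k>512\,b\log b$ and $m=\lceil256\log(4k)\rceil$. Call a $k$-corner *short* if its side satisfies $0<y<2^{2^L}$.

1. If $mb^2<(k/2-1)\log_2r$, then $\mathbb Z^k$ has an $r$-colouring with no monochromatic short corner.
2. If $mb^2+\log q<k/(2q)$, then $\mathbb Z^k$ has a $q$-colouring in which every short corner contains all $q$ colours.

**Proof.** Take $\psi$ from Proposition 4 and $\pi_1,\dots,\pi_m$ from Lemma 5. Let $\Pi_t:\mathbb Z^k\to\mathbb Z^b$ be the linear map with $\Pi_te_i=e_{\pi_t(i)}$. Define
$$\Psi(x)=\big(\psi(\Pi_1x),\dots,\psi(\Pi_mx)\big)\in[2^b]^m.$$

Consider a short corner $(x+ye_i)_{i\in[k]}$. By Proposition 4, each function
$$f_t(j)=\psi(\Pi_tx+ye_j)\qquad(j\in[b])$$
is spread. Also $\psi(\Pi_t(x+ye_i))=f_t(\pi_t(i))$. So the image of the corner under $\Psi$ is exactly $S_f$.

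Let $\mathcal S$ be the family of all sets $S_f$, where $f$ ranges over $m$-tuples of spread functions $[b]\to[2^b]$. Then $|\mathcal S|\le2^{mb^2}$, and every member of $\mathcal S$ has at least $k/2$ elements.

For part 1, choose $F:[2^b]^m\to[r]$ uniformly at random. The probability that $F$ is constant on some member of $\mathcal S$ is at most
$$2^{mb^2}r^{1-k/2}<1.$$

For part 2, choose $F:[2^b]^m\to[q]$ uniformly at random. The probability that some member of $\mathcal S$ misses some colour is at most
$$2^{mb^2}q(1-1/q)^{k/2}\le\exp\big(mb^2+\log q-k/(2q)\big)<1.$$

In each case, fix an $F$ for which the bad event does not occur. Then $F\circ\Psi$ is the required colouring. ∎

## 5. Proofs of Theorems 1 and 2

Both theorems are trivial when the top exponent is $0$, because $[k]^1$ is a single line. We assume from now on that it is at least $1$.

**Many colours.** Suppose that $b=640L\le k$ and $2^b\le r$. Choose a surjection $\pi:[k]\to[b]$. The linear map $e_i\mapsto e_{\pi(i)}$ sends each $k$-corner onto a $b$-corner of the same side. Pulling back the colouring of Proposition 4 and using (2), we obtain
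$$\mathrm{HJ}(k,r)\ge2^{2^L}\qquad\text{whenever }640L\le\min(k,\log_2r).\tag{7}$$
This proves the last assertion of Theorem 1.

**Parameters.** Put $\rho=\log_2r$ for Theorem 1, and $\rho=1/q$ for Theorem 2. In both cases
$$L=\lfloor10^{-6}\sqrt{k\rho/\log k}\rfloor.$$
Let $b=640L$ and $m=\lceil256\log(4k)\rceil$. Since $L\ge1$ and $\rho\le k$, we have $k\ge10^6$, and so $m\le300\log k$. Therefore
$$mb^2\le300\cdot640^2\cdot10^{-12}\,k\rho<10^{-3}k\rho.\tag{8}$$
If also $\rho<k/\log k$, then $b\le640\cdot10^{-6}k/\log k$, and hence
$$512\,b\log b\le512\cdot640\cdot10^{-6}\,k<k.\tag{9}$$

**Proof of Theorem 1.** If $\rho\ge k/\log k$, then $L\le10^{-6}\rho$. Thus $640L\le\rho\le k$, and (7) applies.

Otherwise (9) holds, and (8) gives $mb^2<(k/2-1)\rho$. Apply part 1 of Proposition 6, and then (2) with $n=2^{2^L}-1$. ∎

**Proof of Theorem 2.** Here $\rho=1/q<k/\log k$, so (9) holds. Since $L\ge1$, we have
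$$\log q\le\log k\le10^{-12}k/q.$$
Together with (8), this gives $mb^2+\log q<k/(2q)$. Part 2 of Proposition 6 and (2) give the colouring. The complement of its smallest colour class contains no line and has density at least $1-1/q$. ∎

**Drawn positions in tic-tac-toe.** On the board $[K]^n$, each coordinate of a winning line is constant, runs from $1$ to $K$, or runs from $K$ to $1$, and at least one coordinate is not constant. The letterwise fold $i\mapsto\min(i,K+1-i)$ sends each winning line onto a line in $[\lceil K/2\rceil]^n$.

Pull back the colouring of Theorem 2 with $q=3$. Each of its two smallest classes has at most half of the cells. Give one of them to each player, and share out the third class so that the players' totals differ by at most one. Every winning line then contains cells of both players. So for large $K$, a drawn final position exists in every dimension up to $2^{2^{c\sqrt{K/\log K}}}$, where $c>0$ is an absolute constant.

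## 6. Fixed alphabets

Let
$$Z_k(N)=\Big\{z\in\mathbb Z^k:\ \sum_iz_i=0,\ \ \max_i|z_i|\le N\Big\}.$$
Let $\gamma_k(N)$ be the least number of colours needed to colour $Z_k(N)$ so that no $k$-corner contained in it is monochromatic. Giving all points different colours shows that $\gamma_2(N)\le2N+1$.

**Lemma 7.** Let $k\ge3$, $Q\ge2$ and $d,N\ge1$ be integers with $N<Q^d$. Then
$$\gamma_k(N)\le(2k)^d\,\gamma_{k-1}(4k^3dQ^2)^k.$$

**Proof.** *Carries.* For an integer $t$ with $|t|\le N$, let $v(t)\in\mathbb Z^d$ be the vector of base-$Q$ digits of $|t|$, multiplied by the sign of $t$. Then $\sum_{\nu=0}^{d-1}v(t)_\nu Q^\nu=t$, so $v$ is injective.

For $z\in Z_k(N)$, define the carry vector
$$\kappa(z)=\sum_{i=1}^kv(z_i).$$
Its entries satisfy $|\kappa_\nu|<kQ$ and $\sum_\nu\kappa_\nu Q^\nu=0$. Reducing this equation modulo $Q^{\nu+1}$ shows that $\kappa_0,\dots,\kappa_{\nu-1}$ determine $\kappa_\nu$ modulo $Q$. Hence $\kappa$ takes at most $(2k)^d$ values.

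Put $V_i(z)=k\,v(z_i)-\kappa(z)$. The entries of these vectors have absolute value at most $2kQ$, and $\sum_iV_i(z)=0$.

*Inner products.* For each $\ell\in[k]$, define a vector $G_\ell(z)$ with coordinates indexed by $j\in[k]\setminus\{\ell\}$:
$$G_\ell(z)_j=(k-1)\langle V_\ell(z),V_j(z)\rangle+\|V_\ell(z)\|^2.$$
These $k-1$ coordinates sum to $(k-1)\langle V_\ell(z),\sum_{j=1}^kV_j(z)\rangle=0$. Each has absolute value at most $N':=4k^3dQ^2$. So, listing its coordinates in order, we have $G_\ell(z)\in Z_{k-1}(N')$.

Let $\chi'$ be a colouring of $Z_{k-1}(N')$ with $\gamma_{k-1}(N')$ colours and no monochromatic $(k-1)$-corner. Define
$$\chi(z)=\big(\kappa(z),\ \chi'(G_1(z)),\dots,\chi'(G_k(z))\big).$$
This uses at most the stated number of colours.

*No corner is monochromatic.* Suppose that the points $z^i=x+ye_i$, for $i\in[k]$, lie in $Z_k(N)$ and have the same colour, where $y\ne0$. They have a common carry vector $\kappa$. Each $x_j$ is a coordinate of some $z^i$, so $|x_j|\le N$. Put
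$$X_j=k\,v(x_j)-\kappa,\qquad Y=-\sum_{j=1}^kX_j.$$

For $j\ne i$ we have $V_j(z^i)=X_j$. Since the vectors $V_j(z^i)$ sum to zero, it follows that $V_i(z^i)=X_i+Y$. In particular,
$$Y=k\big(v(x_i+y)-v(x_i)\big)\ne0.$$
Now $\sum_\ell\langle X_\ell,Y\rangle=-\|Y\|^2\ne0$, so we may fix an index $\ell$ with $\langle X_\ell,Y\rangle\ne0$. Define
$$x'_j=(k-1)\langle X_\ell,X_j\rangle+\|X_\ell\|^2\quad(j\ne\ell),\qquad y'=(k-1)\langle X_\ell,Y\rangle\ne0.$$

For every $i\ne\ell$ we have $V_\ell(z^i)=X_\ell$, and therefore
$$G_\ell(z^i)=x'+y'e_i.$$
These $k-1$ points form a $(k-1)$-corner in $Z_{k-1}(N')$. They all have the same colour under $\chi'$, which is a contradiction. ∎

**Proof of Theorem 3.** We show by induction on $k\ge2$ that
$$\log\gamma_k(N)=O_k\big((\log N)^{1/(k-1)}\big)\qquad(N\ge3).\tag{10}$$
The case $k=2$ follows from $\gamma_2(N)\le2N+1$. For $k\ge3$, set
$$t=(\log N)^{1/(k-1)}\ge1,\qquad d=\lceil t\rceil,\qquad Q=\lfloor N^{1/d}\rfloor+1.$$
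Then $N<Q^d$ and $\log Q\le t^{k-2}+\log2$. Thus $\log(4k^3dQ^2)=O_k(t^{k-2})$. Lemma 7 and the induction hypothesis give
$$\log\gamma_k(N)\le d\log(2k)+O_k\big((t^{k-2})^{1/(k-2)}\big)=O_k(t).$$
This proves (10).

The map $u\mapsto k\tau(u)-(n,\dots,n)$ sends $[k]^n$ into $Z_k(kn)$, and by (2) it sends lines onto $k$-corners. So there is a constant $C_k$ such that, for every $n\ge2$, the cube $[k]^n$ has a colouring with at most $\exp(C_k(\log n)^{1/(k-1)})$ colours and no monochromatic line. Its largest colour class gives the bound on $c_{n,k}$.

Given $r$, take $n=\lfloor\exp((C_k^{-1}\log r)^{k-1})\rfloor$. If $n\ge2$, this colouring uses at most $r$ colours, so $\mathrm{HJ}(k,r)\ge n+1$. If $n=1$, the same inequality is trivial. ∎

## 7. Concluding remarks

Estimate (10) also improves the exponent in the problem studied in [9]. There, player $i$ sees all of $x_1,\dots,x_k\in[N]$ except $x_i$, and the players must decide whether $y=N-\sum_jx_j$ is zero. Player $i$ can compute the point $x-Ne_k+ye_i\in Z_k(kN)$. In an optimal colouring of $Z_k(kN)$, these $k$ points have the same colour exactly when $y=0$. So one player announces a colour and the others confirm it. This costs $O_k((\log N)^{1/(k-1)})$ bits, compared with $O_k((\log N)^{1/\lceil\log_2k\rceil})$ in [9].

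We have not determined the true growth rate of $\mathrm{HJ}(k,2)$. Our top exponent is linear in $k$ for $2^k$ colours, but only of order $\sqrt{k/\log k}$ for two colours. Whether $\mathrm{HJ}(k,2)\ge2^{2^{ck}}$ remains open.
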